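\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[DIV=12,oneside]{typearea}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}^{d-1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mo}{mo}
\DeclareMathOperator{\osc}{osc}
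\DeclareMathOperator{\dist}{dist}

\begin{document}
\allowdisplaybreaks
\title{The fractional Poisson kernel and the geometry of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Kenig--Toro theorem for the fractional Dirichlet problem. A bounded regular open set is vanishing chord-arc if and only if the logarithm of its normalized Poisson kernel, or Green function, has vanishing mean oscillation at the boundary. Neither flatness nor finite surface measure is assumed. For sufficiently flat sets, we also find how much this logarithm may oscillate. Below $\pi s/\sqrt{1-s^2}$, the boundary is Ahlfors regular and rectifiable. Above this value, its dimension can exceed $d-1$. In particular, optimal $C^s$ regularity holds in some snowflakes.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The fractional Laplacian of order $2s\in(0,2)$ in dimension $d\ge2$ is
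\[
(-\Delta)^sw(x):=c_{d,s}\,\mathrm{p.v.}\int_{\R^d}\frac{w(x)-w(x')}{|x-x'|^{d+2s}}\dd x'.
\]
Let $\Omega\subset\R^d$ be a nonempty bounded open set which equals the interior of its closure. We write $\Omega^-:=\R^d\setminus\overline\Omega$ and $d_x:=\dist(x,\partial\Omega)$. The inhomogeneous Dirichlet problem
\begin{equation}\label{eq:main}
(-\Delta)^sw=0\ \text{ in }\Omega,\qquad w=g\ \text{ on }\Omega^c
\end{equation}
is solved at $x_0\in\Omega$ by integrating $g$ against the $s$-harmonic measure. On $\Omega^-$, the density of this measure is the Poisson kernel $P(x_0,\cdot)=-(-\Delta)^sG(x_0,\cdot)$, where $G$ is the Green function.

Near a smooth boundary, $G(x_0,x)\asymp d_x^s$ and $P(x_0,x)\asymp d_x^{-s}$. These rates underlie the optimal $C^s$ regularity \cite{RoSe14,Grb15}, the Hopf lemma, and the sharp modulus of continuity for \eqref{eq:main} found by Grube \cite{Gru25}. The smoothness needed for them has been lowered to conditions of Dini type \cite{Gru24,ChSo25,GrRo26}.

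For the Laplacian, the Poisson kernel also detects the geometry. Kenig and Toro \cite{KeTo97,KeTo99,KeTo03} proved that a sufficiently flat domain with Ahlfors regular boundary is vanishing chord-arc, i.e., has its normal in VMO, exactly when the logarithm of its Poisson kernel is in VMO. In that theory, harmonic measure is a probability measure on the boundary, so a lower bound on the kernel controls the area. For $s<1$, harmonic measure lives in the exterior and this mechanism is lost.\smallskip

\textbf{Goal:} We want to identify the sets whose fractional Poisson kernel behaves like that of a half-space, and to decide when the rates $d_x^{\pm s}$ force the boundary to have finite area.\smallskip

Fix $x_0\in\Omega$, put $u:=G(x_0,\cdot)$ and $c_s:=\Gamma(1+s)/\Gamma(1-s)$, and define
\[
\psi(x):=\frac{G(x_0,x)}{d_x^s}\quad\text{for }x\in\Omega,\qquad
\psi(x):=\frac{P(x_0,x)\,d_x^s}{c_s}\quad\text{for }x\in\Omega^-.
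\]
The normalization makes $\psi\equiv1$ for the half-space solution $(x_d)_+^s$. Let $O$ stand for either $\Omega$ or $\Omega^-$. Since no surface measure is available, we average over the layers $O_\tau:=\{x\in O\mid d_x<\tau\}$ and set
\begin{align*}
\mo(O)&:=\limsup_{R\to0}\ \sup_{z\in\partial\Omega}\ \inf_{a\in\R}\ \sup_{0<\tau\le R}\ \fint_{O_\tau\cap B_R(z)}\min\{1,|\log\psi-a|\}\dd x,\\
\osc(O)&:=\limsup_{R\to0}\ \sup_{z\in\partial\Omega}\ \sup_{x,x'\in O\cap B_R(z)}\log\frac{\psi(x)}{\psi(x')}.
\end{align*}
Note that $\mo(O)\le\osc(O)$. Our first main result is a nonlocal Kenig--Toro theorem.

\begin{theorem}\label{th:KT}
Let $s\in(0,1)$, $d\ge2$, and let $\Omega\subset\R^d$ be a bounded open set which equals the interior of its closure. The following are equivalent.
\begin{enumerate}
\item[(i)] $\Omega$ is vanishing chord-arc.
\item[(ii)] The Green function satisfies $\mo(\Omega)=0$.
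\item[(iii)] The Poisson kernel satisfies $\mo(\Omega^-)=0$.
\end{enumerate}
\end{theorem}

The geometric notions are defined in Section \ref{sec:prelims}. In short, $\Omega$ is $\delta$-flat if it is within $\delta R$ of a half-space in all boundary balls of small radius $R$. It is vanishing chord-arc if this holds for every $\delta$ and the area of the boundary in these balls is asymptotically that of a disc.

Our second main result concerns oscillations that are not small. Set
\[
L_s:=\frac{\pi s}{\sqrt{1-s^2}}.
\]

\begin{theorem}\label{th:threshold}
For every $L<L_s$ there is $\delta=\delta(d,s,L)>0$ with the following property. If $\Omega$ is $\delta$-flat and $\osc(\Omega)\le L$ or $\osc(\Omega^-)\le L$, then $\partial\Omega$ is Ahlfors regular and rectifiable.
\end{theorem}

For small oscillations, flatness is automatic. This gives a converse to boundary regularity.

\begin{corollary}\label{cor:converse}
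There is $L_0=L_0(d,s)>0$ such that $\osc(O)\le L_0$ alone makes $\partial\Omega$ Ahlfors regular and rectifiable. If $\psi|_O$ extends continuously to $\partial\Omega$ with positive values, then $\Omega$ is vanishing chord-arc.
\end{corollary}

The constant $L_s$ is sharp for every order and every dimension.

\begin{theorem}\label{th:counter}
For every $L>L_s$ and $\delta>0$ there is a bounded $\delta$-flat open set $\Omega\subset\R^d$ such that $\osc(\Omega)\le L$ and $\osc(\Omega^-)\le L$, while the Hausdorff dimension of $\partial\Omega$ is larger than $d-1$.
\end{theorem}

This phenomenon is nonlocal. If the classical Green function of a flat domain is comparable to $d_x$, then harmonic measure is Ahlfors regular, and hence so is the boundary. Accordingly, $L_s\to\infty$ as $s\to1$. On the fractals of Theorem \ref{th:counter}, solutions to \eqref{eq:main} have the modulus of continuity that \cite{Gru25} obtains under a Dini condition on the boundary.

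\begin{corollary}\label{cor:modulus}
Let $\Omega$ be as in Theorem \ref{th:counter} with $\delta$ small. Let $g:\Omega^c\to\R$ have a bounded nondecreasing modulus of continuity $\omega$. Then the solution $w$ to \eqref{eq:main} satisfies
\[
|w(x)-w(x')|\le C(d,s,\Omega)\,|x-x'|^s\int_{|x-x'|}^\infty\frac{\omega(t)}{t^{1+s}}\dd t\qquad\text{for all }x\ne x'\text{ in }\R^d.
\]
\end{corollary}

\begin{remark}\
\begin{enumerate}
\item[(i)] In the situation of Theorem \ref{th:KT}, $\log\psi$ has a trace in $\mathrm{VMO}(\partial\Omega)$, see Remark \ref{rem:trace}.
\item[(ii)] The classical theorem fails without a flatness assumption for $d\ge4$, see \cite{AMT17}. We can omit it because our conditions involve whole layers, which is where the fractional Poisson kernel lives.
\item[(iii)] We treat only the fractional Laplacian, and we do not decide the case $L=L_s$.
\end{enumerate}
\end{remark}

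\subsection{Key idea}
From the Caffarelli--Silvestre extension of $u$ we build a smooth function $X$, which is close to $\frac1s\log\psi$, and a symmetric matrix $A$, which vanishes for half-space solutions. In flat sets we prove an area formula of the type
\[
\frac1\tau\int_{O_\tau}F(X)\dd x-\frac1R\int_{O_R}F(X)\dd x\approx\frac12\int_{\text{scales in }(\tau,R)}QF(X)\,|A|^2\dd\mu
\]
for a positive measure $\mu$ and all test functions $F$, where
\begin{equation}\label{eq:Q}
QF:=F''-2sF'+F.
\end{equation}
The choice $F=1$ shows that $|A|^2$ is the rate at which area is created. Other choices show that $X$ diffuses while this happens. On an interval of length $\ell$, the top Dirichlet eigenvalue of $Q$ is $1-s^2-\pi^2/\ell^2$. Its sign decides whether the area can grow forever while $X$ stays in the interval, and it changes at $s\ell=L_s$.

\subsection{Related results}
We refer to \cite{FeRo24} for the boundary regularity theory of nonlocal equations. Beyond the Dini class, almost optimal regularity in Reifenberg flat sets is proved in \cite{Pra25}, and H\"older regularity with some exponent is characterized by capacity density in \cite{KLW26}. The boundary Harnack principle holds in all open sets \cite{Bog97,BKK08}. The closest nonlocal work is \cite{CFR26}. There, Colombo, Fern\'andez-Real, and Ros-Oton prove Dahlberg's theorem for the fractional Laplacian in Lipschitz domains. They normalize the Poisson kernel by $d_x^s$ and estimate it on level sets of the distance, which suggests the use of layers. Results that lead from the solution to the geometry are known for the thin one-phase problem, where $u/d_x^s$ is constant on the boundary, see \cite{DeRo12,EKPSS21}.

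In the local case, that direction goes back to \cite{AlCa81} and includes, besides the work of Kenig and Toro, the rectifiability theorem \cite{AHM+16}. Green functions are compared with distance functions in \cite{DEM21,DaMa22}. The use of convexity in Lemma \ref{lem:flat} has a precedent in \cite{DEM21}. Viewing the logarithm of a boundary derivative as a diffusion is Makarov's idea \cite{Mak85}, and snowflakes governed by a small gain at each scale are due to Wolff \cite{Wol95}. Our function $p$ below is a $P$-function in the spirit of \cite{Mod85}.

\subsection{Outline}
Section \ref{sec:prelims} collects definitions and known results. Section \ref{sec:area} contains the area formula. Theorems \ref{th:KT} and \ref{th:threshold} are proved in Section \ref{sec:reg}, and the snowflakes are constructed in Section \ref{sec:cex}.

\section{Preliminaries}\label{sec:prelims}

We call $\Omega$ \emph{$(\delta,R_0)$-flat} if for all $z\in\partial\Omega$ and $R\le R_0$ there is a unit vector $\nu$ with
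\[
B_R(z)\cap\{(x-z)\cdot\nu>\delta R\}\subset\Omega,\qquad B_R(z)\cap\{(x-z)\cdot\nu<-\delta R\}\subset\Omega^-.
\]
It is \emph{$\delta$-flat} if this holds for some $R_0>0$. It is \emph{vanishing chord-arc} if it is $\delta$-flat for all $\delta>0$ and
\[
\limsup_{R\to0}\sup_{z\in\partial\Omega}\frac{\cH(\partial\Omega\cap B_R(z))}{\omega_{d-1}R^{d-1}}\le1,
\]
where $\omega_{d-1}$ is the volume of the unit ball of $\R^{d-1}$. For the description by the normal vector, see \cite{KeTo97,KeTo99}. The boundary is \emph{Ahlfors regular} if the above quotient is bounded above and below, uniformly in $z$ and small $R$.

Suppose that $\Omega$ is $(\delta,R_0)$-flat with $\delta$ small depending on $d$. Let $z\in\partial\Omega$ and $\tau\le R\le R_0$. We use three geometric facts.
\begin{enumerate}
\item[(G1)] We have $|O_\tau\cap B_R(z)|\ge C^{-1}\tau R^{d-1}$ and $\cH(\partial\Omega\cap B_R(z))\ge C^{-1}R^{d-1}$. Indeed, each line parallel to $\nu$ through $B_{R/2}(z)$ crosses $\partial\Omega\cap B_{3R/4}(z)$.
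\item[(G2)] The set $\partial\Omega\cap B_R(z)$ is covered by $C(R/\tau)^{d-1/2}$ balls of radius $\tau$. To see this, cover it by $CK^{d-1}\le K^{d-1/2}$ boundary balls of radius $R/K$, for a fixed large $K$, and iterate.
\item[(G3)] If $\liminf_{\tau\to0}\tau^{-1}|O_\tau|<\infty$, then $\partial\Omega$ is rectifiable and
\[
\int_{\partial\Omega}\varphi\dd\cH\le\liminf_{\tau\to0}\frac1\tau\int_{O_\tau}\varphi\dd x
\]
for continuous $\varphi\ge0$. Indeed, the functions $\min\{1,d_x/\tau\}\1_O$ converge to $\1_O$ and have gradients of length $\tau^{-1}\1_{O_\tau}$. By flatness, $\partial\Omega$ is the essential boundary of $O$. Now apply the theorems of De Giorgi and Federer \cite[Theorems 15.9 and 16.2]{Mag12}.
\end{enumerate}
We fix a nonnegative $\theta\in C_c^\infty((-1,1)^d)$ with $\sum_{j\in\mathbb Z^d}\theta(\cdot-j)=1$.\smallskip

Let $L^1_{2s}:=L^1(\R^d,(1+|x|)^{-d-2s}\mathrm dx)$. Equations and inequalities for $(-\Delta)^s$ are understood in distributions. The Green function $u$, extended by zero, is positive in $\Omega$ and $s$-harmonic in $\Omega\setminus\{x_0\}$. It satisfies $(-\Delta)^su\le0$ in $\R^d\setminus\{x_0\}$. We use the following known results.
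\begin{enumerate}
\item[(F1)] For $0\le w\in L^1_{2s}$, put $T_hw(x):=h^{2s}\int w(x')(h+|x-x'|)^{-d-2s}\dd x'$. If $w$ is a subsolution in $B_h(x)$, then $w(x)\le CT_hw(x)$. If it is a supersolution there, then $w(x)\ge C^{-1}T_hw(x)$. Here $w$ is the semicontinuous representative \cite[Section 2.2]{Sil07}. All derivatives of an $s$-harmonic function are locally bounded by its $L^1_{2s}$ norm \cite{FeRo24}.
\item[(F2)] In bounded Lipschitz sets, bounded solutions to \eqref{eq:main} are unique \cite{Bog97}. The nonnegative, locally bounded functions which are $s$-harmonic in $\{x\cdot\nu>0\}$ and vanish elsewhere are the nonnegative multiples of $(x\cdot\nu)_+^s$, see \cite[Section 3]{BaBo04}.
\item[(F3)] Let $H$ be the region above a graph of $C^2$ norm at most one. If $w$ is $s$-harmonic in $H\cap B_1$ and vanishes on $B_1\setminus H$, then for some $\alpha>0$ the $C^\alpha(H\cap B_{1/2})$ norm of $w/\dist(\cdot,\partial H)^s$ is at most $C(\|w\|_{L^\infty(B_1)}+\|w\|_{L^1_{2s}})$, see \cite{RoSe14,RoSe17}.
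\item[(F4)] Let $w_1,w_2\ge0$ be continuous in $B_R(z)$, $s$-harmonic in $\Omega\cap B_R(z)$, and zero on $B_R(z)\setminus\Omega$. Then $w_1(x)w_2(x')\le C(d,s)w_1(x')w_2(x)$ for $x,x'\in\Omega\cap B_{R/2}(z)$, see \cite{BKK08}.
\item[(F5)] In $(\delta,R_0)$-flat sets with $\delta$ small, solutions with bounded H\"older data satisfy a H\"older estimate up to the boundary, with uniform constants \cite[Theorem 1.2]{KLW26}.
\item[(F6)] For $y>0$, let $U(\cdot,y)$ be the convolution of $u$ with the probability density proportional to $y^{2s}(|x|^2+y^2)^{-(d+2s)/2}$. Then $\operatorname{div}(y^{1-2s}\nabla U)=0$, see \cite{CaSi07}. Near points $(x,0)$ at which $u$ is $s$-harmonic, the even extension of $U$ is smooth, and its derivatives are locally bounded by its local supremum \cite{STV21}.
\end{enumerate}

We write $Z=(x,y)$ and $d_Z:=(d_x^2+y^2)^{1/2}$, and define
\begin{equation}\label{eq:f}
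f:=\frac1s\log U-\log\frac y2,\qquad c:=-y\,\partial_yf,\qquad\gamma:=1-c^2.
\end{equation}
The equation for $U$ becomes
\begin{equation}\label{eq:pde}
y^2\Delta f+y\,\partial_yf=s\,(1-y^2|\nabla f|^2).
\end{equation}
Wherever $|c|<1$, we also set
\begin{equation}\label{eq:X}
t:=\operatorname{artanh}c,\qquad X:=f-t,\qquad r:=\frac y{\sqrt\gamma},\qquad\rho:=\log r,\qquad\mathrm d\mu:=\frac y{2r^3}\dd x\dd y.
\end{equation}
The letter $c$ without an index always denotes the function in \eqref{eq:f}.

Our \emph{model} is $(x\cdot\nu)_+^s$. For it,
\[
r=\sqrt{(x\cdot\nu)^2+y^2},\qquad U=\Big(\frac{r+x\cdot\nu}2\Big)^s,\qquad c=\frac{x\cdot\nu}r,\qquad X=0,
\]
and $\mu$ is the product of $\frac12\,\mathrm d\rho\dd c$ with Lebesgue measure on $\nu^\perp$.

To \emph{rescale at $(z,R)$} means to replace $\Omega$ by $(\Omega-z)/R$ and $u$ by $aR^{-s}u(z+R\,\cdot)$, for some $a>0$. This preserves $c$, divides $r$ by $R$, and adds $\frac1s\log a$ to both $X$ and $\frac1s\log\psi$.

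\section{An area formula}\label{sec:area}

In this section, $\Omega$ is $(\delta,R_0)$-flat with $R_0\le d_{x_0}$. We write $o(1)$ for quantities which tend to zero as $\delta\to0$, uniformly in the set, the point, and the scale. The rate may depend on $d$, $s$, and on parameters that are fixed before $\delta$. We begin by comparing $u$ with the model.

\begin{lemma}\label{lem:model}
Fix $K\in\mathbb N$. Let $z\in\partial\Omega$ and $R\le\sqrt\delta R_0$. There are $a>0$ and a unit vector $\nu$ such that the following holds after rescaling at $(z,R)$.
\begin{enumerate}
\item[(1)] In $B_K$, the sets $\Omega$ and $\{x\cdot\nu>0\}$ agree outside a slab $\{|x\cdot\nu|\le o(1)\}$. Moreover, $u-(x\cdot\nu)_+^s=o(1)$ in $L^1_{2s}$.
\item[(2)] We have $\psi=1+o(1)$ on $B_K\cap\{d_x\ge1/K\}$.
\item[(3)] On $\{|Z|\le K,\ d_Z\ge1/K\}$, we have $|c|<1$ for $y>0$. On this set, the functions $c,r,X,\nabla_xf$ extend smoothly and evenly across $y=0$ and differ from those of the model by $o(1)$ in $C^K$.
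\end{enumerate}
\end{lemma}

\begin{proof}
Consider a sequence of rescaled functions $u_j$ with $\delta_j\to0$ and $\|u_j\|_{L^1_{2s}}=1$. Along a subsequence, the sets converge locally to a half-space $\{x\cdot\nu>0\}$, and the poles tend to infinity. By (F1), the $u_j$ are locally bounded and converge in $L^1_{\rm loc}$, and smoothly inside the half-space. The limit $u_\infty\ge0$ vanishes outside the half-space.

Let $b:=1-\|u_\infty\|_{L^1_{2s}}\ge0$. For a test function $\phi$, we have $(1+|x|)^{d+2s}(-\Delta)^s\phi(x)\to-c_{d,s}\int\phi$ as $|x|\to\infty$. Hence $(-\Delta)^su_\infty=c_{d,s}b$ in the half-space. Comparison with the torsion function of a ball gives $u_\infty\ge C^{-1}b\,(x\cdot\nu)_+^{2s}$. Since $u_\infty\in L^1_{2s}$, we get $b=0$. So the convergence holds in $L^1_{2s}$, and (F2) yields (1) and (2).

The extensions converge smoothly in $\{y>0\}$. Near points $(x,0)$ with $x\cdot\nu>0$, they are even and converge smoothly by (F6). There we use
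\[
f+\log\frac y2=\frac1s\log U,\qquad\frac{1-c}{y^2}=\frac{\partial_yU}{syU}.
\]
Near points $(x,0)$ with $x\cdot\nu<0$, the convolution formula shows that $\tilde U:=y^{-2s}U$ is even and converges smoothly. There we use
\[
f-\log(2y)=\frac1s\log\tilde U,\qquad\frac{1+c}{y^2}=-\frac{\partial_y\tilde U}{sy\tilde U}.
\]
For the model, $U$, $\tilde U$, and the two quotients are positive in the respective regions. The terms $\log y$ cancel in $X$, and (3) follows.
\end{proof}

In particular, $r=(1+o(1))d_Z$ and $r|\nabla X|=o(1)$ whenever $0<d_Z\le\sqrt\delta R_0$. We work in this region. Indices run from $1$ to $d+1$, and repeated indices are summed. Let $e$ be the unit vector in the $y$-direction and set
\[
D:=y\nabla,\qquad n:=Df,\qquad v:=e+cn.
\]
Then $n\cdot e=-c$, $v\cdot e=\gamma$, and $[D_k,D_i]=e_kD_i-e_iD_k$. We define a function $p$ and a matrix $A$ by
\begin{equation}\label{eq:pA}
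|n|^2=1-\gamma p,\qquad D_in_j=\gamma A_{ij}-n_iv_j.
\end{equation}
The commutation rule shows that $A$ is symmetric, and \eqref{eq:pde} reads $D_in_i=s\gamma p$. We also need the operators
\[
N:=\gamma^{-1}n\cdot D,\qquad V:=\gamma^{-1}v\cdot D,\qquad W:=\gamma^{-1}DX\cdot D,\qquad\cD:=\gamma^{-1}D_iD_i
\]
and the functions
\[
\eta:=NX,\qquad\xi:=VX,\qquad S:=WX.
\]
In the model, $N=\partial_c$ and $V=\partial_\rho$. The divergence with respect to $\mu$ is given by
\begin{equation}\label{eq:Div}
\Div(\gamma^{-1}w\cdot D)=\gamma^{-1}(D_iw_i-w\cdot D\rho).
\end{equation}
Directly from the definitions,
\begin{equation}\label{eq:basic}
\begin{gathered}
Dt=n-DX,\qquad Dc=\gamma Dt,\qquad D\rho=v-cDX,\\
n\cdot v=-c\gamma p,\qquad|v|^2=\gamma(1-c^2p),\\
Nt=\gamma^{-1}-p-\eta,\qquad Vt=-cp-\xi,\qquad Wt=\eta-S,\\
N\rho=-c(p+\eta),\qquad V\rho=1-c^2p-c\xi,\qquad W\rho=\xi-cS.
\end{gathered}
\end{equation}

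Call a function $h$ \emph{small} if $D^kh=o(1)$ for each fixed $k\ge0$. We have
\begin{gather*}
p=1-r^2|\nabla_xf|^2,\qquad\eta=r^2\big(\nabla_xf\cdot\nabla_xX-c\,y^{-1}\partial_yX\big),\qquad\xi=c\eta+r^2y^{-1}\partial_yX,\\
S=r^2|\nabla X|^2,\qquad A_{ij}=r^2(\partial_{ij}f+c\,\partial_if\partial_jf)\quad\text{for }i,j\le d.
\end{gather*}
These functions and $DX$ vanish for the model. By Lemma \ref{lem:model}(3), they are small, uniformly up to $y=0$. By \eqref{eq:A} below, all entries of $A$ are then small. The functions $c$, $n$, and $v$ are bounded, and so are their $D$-derivatives.

\begin{lemma}[Pointwise identities]\label{lem:identities}
The tensor
\[
T_{kij}:=D_kA_{ij}-(v_k-2cD_kX)A_{ij}+n_in_jD_kX
\]
is symmetric in all three indices. Moreover,
\begin{gather}
Ae=DX,\qquad An=-\tfrac12Dp-cp\,DX,\qquad\tr A=(s-c)p,\label{eq:A}\\
\Div N=(s+c)p+c\eta,\qquad\Div V=c\xi+(2c^2-1+cs)p-\gamma\eta,\label{eq:NV}\\
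\Div W=\xi+(2c-s)p+2(c-s)\eta-cS,\label{eq:W}\\
\cL p=-2|A|^2+o(1)\,p,\qquad\text{where }\cL:=\cD+2(s-c)N+4cW-2.\label{eq:bochner}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{eq:A}, differentiate $n\cdot e=-c$ and $|n|^2=1-\gamma p$, and take the trace in \eqref{eq:pA}. The identities \eqref{eq:NV} follow from \eqref{eq:Div}, \eqref{eq:basic}, and $D_iv_i=\gamma(1-\gamma p-\gamma\eta+csp)$.

Next, apply the commutation rule to $n_j$. Insert \eqref{eq:pA}, $D_k\gamma=-2c\gamma D_kt$, and
\begin{equation}\label{eq:Dv}
D_kv_j=n_k(\gamma n_j-cv_j)-\gamma n_jD_kX+c\gamma A_{kj}.
\end{equation}
The terms without a factor $\gamma$ cancel, and the others give $T_{kij}=T_{ikj}$. Symmetry in $i,j$ is clear. The relation $T_{iij}=T_{jii}$ reads
\begin{equation}\label{eq:trace}
D_iA_{ij}=\big((A-\tr A)(v-2cDX)\big)_j+D_j\tr A+|n|^2D_jX-\gamma\eta\,n_j.
\end{equation}

Put $\xi':=\xi-c\eta$. Then $e\cdot DX=\gamma\xi'$ and $e\cdot Dc=-\gamma(c+\gamma\xi')$. From $e\cdot An=n\cdot Ae$ we get
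\begin{equation}\label{eq:eta}
(V-cN)p=\gamma^{-1}e\cdot Dp=-2(\eta+cp\xi').
\end{equation}
With these substitutions, the case $j=d+1$ of \eqref{eq:trace} becomes
\[
\cD X=2\xi+(2c-s)p+2(c-s)\eta-2cS.
\]
Since $\Div W=\cD X-W\rho$, this proves \eqref{eq:W}.

Finally, multiply \eqref{eq:trace} by $n_j$ and use $D_i(An)_i=n_jD_iA_{ij}+\gamma|A|^2-An\cdot v$. This gives
\[
\gamma^{-1}D_i(An)_i=|A|^2+cWp+2c^2pS+N\big((s-c)p\big)+c(p+2\eta)(s-c)p.
\]
By \eqref{eq:A}, the left-hand side equals $-\frac12\cD p-cWp-p(Wc+c\cD X)$. Since $Nc=1+o(1)$, we obtain \eqref{eq:bochner}.
\end{proof}

For the rest of this section we rescale at $(z,R)$, where $z\in\partial\Omega$ and $R\le\delta R_0$, with an arbitrary factor $a$. We fix a radial function $0\le\varphi\in C_c^\infty(B_1)$ with $\int_{\R^{d-1}}\varphi(x',0)\dd x'=1$, and we set
\[
\mathrm d\lambda_\tau:=\tau^{-1}\varphi\1_{O_\tau}\dd x,\qquad m_\tau:=\lambda_\tau(\R^d).
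\]
The number $m_\tau$ is the area of the boundary as seen at scale $\tau$.

Take $0\le\beta\in C_c^\infty((-1,1))$ with integral one. For $0<\tau\le\tau_0<1/3$, let
\[
\zeta:=\varphi(x)\int_{\log\tau}^{\log\tau_0}\beta(\rho-\rho')\dd\rho',\qquad\av h:=\int h\,\zeta\dd\mu.
\]
All $\mu$-integrals are taken inside $\{|x|<1,\ 0<y<1\}$. By \eqref{eq:basic}, $\cD t=sp-\cD X$ is small and $\cD\rho=c\cD t+|Dt|^2$ is bounded. Also, $N\varphi=r^2\nabla_xf\cdot\nabla\varphi$ and $V\varphi=cN\varphi$. Hence $N\zeta$, $V\zeta$, $W\zeta$, $D\zeta$, $D^2\zeta$, and $\cD\zeta$ are bounded by a constant times
\[
\varphi\1_{\{|\rho-\log\tau|<1\}}+\varphi\1_{\{|\rho-\log\tau_0|<1\}}+r\1_{\{r<3\tau_0\}}.
\]
Let $\cR$ be the $\mu$-integral of this function. We write $I\simeq J$ if
\[
|I-J|\le o(1)\big(\av{|A|^2}+\av{|p|}+\cR\big).
\]
Let $\cC$ be the class of smooth functions $g(t,X)$ which are bounded together with all derivatives. Let $\cC_0$ consist of those which vanish for large $|t|$. Subscripts $t$ and $X$ denote partial derivatives. The angular mean of $g$ is
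\[
\bar g(X):=\frac12\int_\R g(t,X)\,\gamma\dd t,\qquad\text{where }\gamma=\cosh^{-2}t.
\]
The next lemma expresses the averages of $p$, $S$, and $\eta$ through that of $|A|^2$.

\begin{lemma}[Averaging]\label{lem:average}
We have $\av{|p|}\le C\av{|A|^2}+o(1)\cR$. Moreover,
\begin{enumerate}
\item[(a)] $\av{g|A|^2}\simeq\av{\bar g|A|^2}$ for $g\in\cC$,
\item[(b)] $\av{gp}\simeq\av{\bar g|A|^2}$ for $g\in\cC$,
\item[(c)] $2\av{gS}\simeq\av{\bar g|A|^2}$ and $\av{g\eta}\simeq0$ for $g\in\cC_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $h_1\equiv h_2$ if $h_1-h_2$ is a finite sum of terms $hA_{ij}A_{kl}$, $hp$, $hD_ip$, and $hD_iD_jp$ with $h$ small. Then $\av{gh_1}\simeq\av{gh_2}$ for $g\in\cC$. Indeed, we can move the derivatives off $p$, because $\Div D_i=2e_i-3D_i\rho$ has bounded $D$-derivatives and $D_i$ produces no boundary term at $y=0$. By \eqref{eq:A}, a small function times an entry of $An$ or of $D(An)$ is $\equiv0$.\smallskip

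\emph{Proof of (a).} Contract $T_{kij}=T_{ikj}$ with $n_kA_{ij}$. This gives
\[
\tfrac12n\cdot D|A|^2\equiv A_{ij}n_kD_iA_{kj}=A_{ij}D_i(An)_j-\gamma\tr A^3+An\cdot Av\equiv0.
\]
We may assume $\bar g=0$. The function $h:=\gamma^{-1}\int_{-\infty}^tg\gamma=-\gamma^{-1}\int_t^\infty g\gamma$ is bounded and solves $h_t=2ch+g$, so it belongs to $\cC$. By \eqref{eq:basic} and \eqref{eq:NV}, we have $\Div(\gamma h|A|^2N)\equiv g|A|^2$. Integration against $\zeta$ proves (a).\smallskip

\emph{Proof of (b).} Define
\[
w(t,X):=k(X)e^{2st}+2\int_0^\infty g(t+t',X)e^{-2st'}\dd t',\qquad\phi:=\int_{-\infty}^t\gamma w,
\]
where $k(X)$ is chosen so that $\int_\R\gamma w\dd t=0$. This is possible because $s<1$. Then $\phi\in\cC$, the function $\phi$ and its derivatives tend to zero as $|t|\to\infty$, and
\[
\phi_{tt}+2(c-s)\phi_t=-2\gamma g.
\]
Integrating this equation in $t$ shows that $\bar\phi=\bar g$.

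We have $\cD=\Div(r^2\nabla\,\cdot\,)+V-cW$ and $\Div\big((s-c)N\big)=-1+o(1)$. So the adjoint of $\cL$ with respect to $\mu$ is
\[
\cL^*=\cD-2V+2(c-s)N-2cW+o(1).
\]
Both $Nt$ and $\gamma^{-1}|Dt|^2=(N-W)t$ equal $\gamma^{-1}+o(1)$. All other coefficients arising from the chain rule are small. Therefore,
\[
\cL^*\phi=\gamma^{-1}\big(\phi_{tt}+2(c-s)\phi_t\big)+o(1)=-2g+o(1).
\]
We test \eqref{eq:bochner} with $\phi\zeta$. The boundary terms at height $y$ are bounded by a multiple of $|\phi|+|\phi_t|+|\phi_X|$. They vanish as $y\to0$, because then $|t|\to\infty$ on the support of $\zeta$. The cross term $\gamma^{-1}D\phi\cdot D\zeta$ equals $\phi_t(N-W)\zeta+\phi_XW\zeta$. Hence the terms with derivatives of $\zeta$ contribute $o(1)\cR$. We find $\av{gp}\simeq\av{\phi|A|^2}$, and (a) gives (b).

For $g=1$, the function $w$ is decreasing in $t$, so $\phi\ge0$. Kato's inequality and \eqref{eq:bochner} give $\cL|p|\ge-2|A|^2-o(1)|p|$. Testing with $\phi\zeta$ and absorbing $o(1)\av{|p|}$ yields the bound for $\av{|p|}$.\smallskip

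\emph{Proof of (c).} Since $Av=DX+cAn$, both $|Av|^2$ and $Av\cdot DX$ are $\equiv\gamma S$. Contracting $T_{kij}=T_{ikj}$ with $v_kA_{ij}$ gives
\[
\tfrac12v\cdot D|A|^2-\gamma|A|^2\equiv D_i(A^2v)_i-(D_iA_{ij})(Av)_j-(A^2)_{ik}D_iv_k-\gamma S.
\]
Here $(D_iA_{ij})(Av)_j\equiv2\gamma S$ by \eqref{eq:trace}, and $(A^2)_{ik}D_iv_k\equiv0$ by \eqref{eq:Dv}. For the vector field $Y:=\frac12|A|^2V-\gamma^{-1}(A^2v)\cdot D$, formula \eqref{eq:Div} now yields
\[
\gamma\Div Y\equiv\gamma\big(|A|^2-2S\big).
\]
On the support of $g$, the function $\gamma$ is bounded below, and $Yg\equiv0$. Integrating against $g\zeta$ and using (a) proves the first claim. For the second, \eqref{eq:eta} gives
\[
\av{g\eta}\simeq\tfrac12\av{p\Div(gV-cgN)}\simeq-\tfrac12\av{\gamma^{-1}(cg)_t\,p}.
\]
The angular mean of $\gamma^{-1}(cg)_t$ is zero, so (b) applies.
\end{proof}

Next we pass from the extension back to $\R^d$. Fix $0\le\phi_0\in C_c^\infty(\R)$ with $\bar\phi_0=1$ and put
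\[
\mathrm d\sigma_\tau:=\varphi(x)\,\phi_0(t)\,\beta(\rho-\log\tau)\dd\mu.
\]
In the next two statements, $F:\R\to\R$ is smooth and bounded together with all derivatives.

\begin{lemma}\label{lem:layers}
Let $\eps>0$. If $\tau$ and $\delta$ are small enough in terms of $d,s,F,\varphi,\eps$, then the numbers
\[
\int F(X)\dd\sigma_\tau,\qquad\int F(X(x,\tau))\dd\lambda_\tau(x),\qquad\int F\big(\tfrac1s\log\psi\big)\dd\lambda_\tau
\]
differ by at most $\eps(1+m_\tau)$. Moreover,
\begin{equation}\label{eq:layers}
m_\tau\le\int_{\partial\Omega}\varphi\dd\cH+\eps(1+m_\tau),\qquad\int_{\{\tau/3<d_Z<3\tau\}}\varphi\dd\mu\le C(1+m_\tau).
\end{equation}
\end{lemma}

\begin{proof}
Fix $K\ge1$, and let $h:=K\tau$ and $\theta_j:=\theta(\cdot/h-j)$. Consider the $j$ for which the support of $\theta_j$ meets $B_1\cap\{d_x<3\tau\}$. For each of them, choose $z_j\in\partial\Omega$ such that $B_{Ch}(z_j)$ contains this support. Let $\varphi_j$ be the infimum of $\varphi$ on this ball, and let $\Pi_j$ be the hyperplane given by Lemma \ref{lem:model} at $(z_j,\tau)$. By (G2) and (G1), there are at most $Ch^{1/2-d}$ such $j$, and
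\[
\sum_j\varphi_jh^{d-1}\le Cm_\tau.
\]

In the model, both $\tau^{-1}\1_{O_\tau}\mathrm dx$ and $\phi_0(t)\beta(\rho-\log\tau)\,\mathrm d\mu$ are products of Lebesgue measure on $\Pi_j$ with a probability measure that lives within distance $3\tau$. Insert $\theta_j$ into any of the three integrals. By Lemma \ref{lem:model}, the result is
\[
\varphi_jF(X(z_j,\tau))\int_{\Pi_j}\theta_j\dd\cH,
\]
up to an error of at most $(C/K+o(1))\varphi_jh^{d-1}+Ch^d$. The errors add up to at most $(C/K+o(1))m_\tau+Ch^{1/2}$. We choose first $K$ and then $\tau$ and $\delta$. This proves the first claim.

Orthogonal projection onto $\Pi_j$ shows that $\int_{\partial\Omega}\theta_j\dd\cH\ge\int_{\Pi_j}\theta_j\dd\cH-o(1)h^{d-1}$. Together with the case $F=1$, this gives the first inequality in \eqref{eq:layers}. The second follows from the above covering with $K=1$.
\end{proof}

We can now prove the main result of this section. Recall $Q$ from \eqref{eq:Q}, and define
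\[
E_\tau(F):=\frac12\int_{\{\tau<d_Z<1\}}F(X)\,|A|^2\varphi\dd\mu.
\]

\begin{proposition}[Area formula]\label{prop:area}
For $\eps>0$ there are $\tau_0,\delta_0>0$, depending only on $d,s,F,\varphi,\eps$, such that for $\delta\le\delta_0$ and $0<\tau\le\tau_0$
\[
\Big|\int F(X(x,\tau))\dd\lambda_\tau(x)-F(X(0,1))-E_\tau(QF)\Big|\le\eps(1+m_\tau).
\]
The same holds with $\frac1s\log\psi(x)$ in place of $X(x,\tau)$. For $F=1$, the estimate reads
\begin{equation}\label{eq:mass}
|m_\tau-1-E_\tau(1)|\le\eps(1+m_\tau).
\end{equation}
\end{proposition}

\begin{proof}
Let $\Psi:=\phi_0(t)F(X)$ and $\Theta:=\Psi_X-\Psi_t+c\Psi$. By \eqref{eq:basic}, \eqref{eq:NV}, and \eqref{eq:W},
\begin{align*}
\Div(\Psi V)&=\Theta\xi+\big((2c^2-1+cs)\Psi-c\Psi_t\big)p-\gamma\Psi\eta,\\
\Div(\Theta W)&=\Theta\xi+(\Theta_X-\Theta_t-c\Theta)S+(2c-s)\Theta p+\big(\Theta_t+2(c-s)\Theta\big)\eta.
\end{align*}
The term $\Theta\xi$ is the only one that Lemma \ref{lem:average} does not control, and it cancels in the difference. Thus $\Div(\Theta W-\Psi V)=g_1S+g_2p+g_3\eta$ with $g_i\in\cC_0$ and
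\[
g_1=(\partial_X-\partial_t)^2\Psi-\Psi,\qquad g_2=(2c-s)\Psi_X+(s-c)\Psi_t+(1-2cs)\Psi.
\]
Expanding gives
\[
g_1+2g_2=\Psi_{XX}-2s\Psi_X+\Psi+(\partial_t-2c)(\Psi_t-2\Psi_X+2s\Psi).
\]
The last term has angular mean zero, because $\gamma(\partial_t-2c)h=(\gamma h)_t$. So the angular mean of $g_1+2g_2$ is $QF$, and Lemma \ref{lem:average} yields
\[
\int(\Psi\,V\zeta-\Theta\,W\zeta)\dd\mu\simeq\tfrac12\av{QF(X)|A|^2}.
\]

By (G2), the set $\{h/2<r<h\}$ has $\mu$-measure at most $Ch^{-1/2}$. Hence the terms on the left with a derivative of $\varphi$ are bounded by $C\tau_0^{1/2}$. Together with \eqref{eq:layers}, this estimate also gives $\cR\le C(\tau_0^{-1/2}+m_\tau)$. Since $V\rho=1+o(1)$ and $W\rho=o(1)$, the remaining terms on the left equal
\[
\int F(X)\dd\sigma_\tau-\int F(X)\dd\sigma_{\tau_0}+o(1)\cR.
\]
By Lemma \ref{lem:model}, the second integral is within $C\tau_0+o(1)$ of $F(X(0,1))$. For fixed $\tau_0$ we arrive at
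\[
\Big|\int F(X)\dd\sigma_\tau-F(X(0,1))-\tfrac12\av{QF(X)|A|^2}\Big|\le C\tau_0^{1/2}+o(1)\big(1+m_\tau+\av{|A|^2}\big).
\]
The case $F=1$ and \eqref{eq:layers} show that $\av{|A|^2}\le C(1+m_\tau)$. Replacing $\frac12\av{QF(X)|A|^2}$ by $E_\tau(QF)$ affects only the regions $\tau/3<d_Z<3\tau$ and $\tau_0/3<d_Z<1$, so it costs $o(1)(1+m_\tau)$. We apply Lemma \ref{lem:layers} and choose first $\tau_0$ and then $\delta_0$.
\end{proof}

\section{Boundary regularity}\label{sec:reg}

The area formula requires flatness. The following lemma derives it from our analytic assumption.

\begin{lemma}\label{lem:flat}
For every $\delta>0$ there is $\eps_0=\eps_0(d,s,\delta)>0$ such that $\mo(O)<\eps_0$ implies that $\Omega$ is $\delta$-flat.
\end{lemma}

\begin{proof}
We may assume $\delta<1$. Let $\eps:=\delta/15$.\smallskip

\textbf{Claim A.} If $\eps_0$ is small, then for every $x\in O$ sufficiently close to $\partial\Omega$ there is a unit vector $\nu$ such that $\ell_x(x'):=d_x+(x'-x)\cdot\nu$ satisfies
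\[
|\dist(\cdot,O^c)-(\ell_x)_+|\le\eps d_x\qquad\text{on }B_{10d_x}(x).
\]

Otherwise, there are sets with $\mo(O_j)\to0$ and violating points $x_j$ as close to the boundary as we wish. We rescale so that $x_j=0$, $d_{x_j}=1$, and $\psi_j(0)=1$. We can arrange that the poles tend to infinity. We can also arrange that, for every $K$, there are constants $a_j$ for which $\log\psi_j-a_j$ tends to zero in measure on $O_j\cap B_K$. Along a subsequence, $\dist(\cdot,O_j^c)$ converges locally uniformly to $\mathsf d:=\dist(\cdot,\cK)$, where $\cK$ is closed and $\mathsf d(0)=1$. It suffices to show that $\cK$ is a half-space.

Put $w_j:=u_j$ if $O=\Omega$. If $O=\Omega^-$, put
\[
w_j(x):=\frac{c_{d,s}}{c_s}\int\frac{u_j(x')}{|x-x'|^{d+2s}}\dd x'.
\]
In both cases, $w_j(0)=1$ gives $\|u_j\|_{L^1_{2s}}\asymp1$, by (F1) or by the formula. For the same reason, a subsequence of $w_j$ converges locally smoothly on $\cK^c$ to a positive function $w$. By the choice of $a_j$, we have $w=\mathsf d^s$ in the first case and $w=\mathsf d^{-s}$ in the second. So $\mathsf d$ is differentiable on $\cK^c$, and every point has a unique nearest point in $\cK$. By Motzkin's theorem, $\cK$ is convex.

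Let $O=\Omega$. Convexity gives an affine function $\ell$ with $|\nabla\ell|=1$, $\ell(0)=1$, and $\mathsf d\ge\ell_+$. By Fatou's lemma, $(-\Delta)^s\mathsf d^s(0)\ge0=(-\Delta)^s\ell_+^s(0)$. Since $\mathsf d^s-\ell_+^s$ is nonnegative and vanishes at the origin, it vanishes identically. Thus $\cK$ is a half-space.

Let $O=\Omega^-$. By (F1), a subsequence of $u_j$ converges weakly-$*$ in $L^\infty_{\rm loc}$ to some $u_\infty\ge0$ supported in $\cK$. If $b\ge0$ is the part of the $L^1_{2s}$ norm lost at infinity, then
\[
\mathsf d(x)^{-s}=\frac{c_{d,s}}{c_s}\Big(b+\int\frac{u_\infty(x')}{|x-x'|^{d+2s}}\dd x'\Big)\qquad\text{on }\cK^c.
\]
Since $\mathsf d$ is unbounded, $b=0$. Hence $u_\infty$ is a nontrivial subsolution in $\R^d$.

Suppose that $\cK$ is not a half-space. Then $\cK\subset\{\ell_1\ge0\}\cap\{\ell_2\ge0\}$ for affine functions with distinct unit gradients. Let $\ell:=1+\ell_1+\ell_2$, $x\in\cK$, and $h:=\ell(x)$. We have $\mathsf d(x-2h\nabla\ell_1)\ge h$, so the last display gives $T_hu_\infty(x)\le Ch^s$. By (F1), $\Lambda:=\sup_\cK u_\infty/\ell^s$ is finite, and it is positive. The function $\Lambda\ell_+^s-u_\infty$ is nonnegative and a supersolution in $B_{h/2}(x)$. For a large $C_0$ independent of $x$, the ball of radius $h/4$ around $x+C_0h(\nabla\ell_2-\nabla\ell_1)$ lies in $\{\ell_1<0\}\cap\{\ell\ge h/2\}$. So (F1) gives $\Lambda h^s-u_\infty(x)\ge C^{-1}\Lambda h^s$ for all $x\in\cK$. This contradicts the definition of $\Lambda$ and proves Claim A.\smallskip

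The step $x\mapsto x+d_x\nu$ stays in $O$ and multiplies $d_x$ by a factor in $[3/2,2]$. We iterate it. If $h$ is small and $x\in\overline O$ satisfies $d_x\le h$, we find $x'\in O$ with
\begin{equation}\label{eq:cork}
h\le d_{x'}\le2h,\qquad|x-x'|\le4h.
\end{equation}
Given $z\in\partial\Omega$ and a small $R$, we can thus choose $x\in O$ with $R\le d_x\le2R$ and $|x-z|\le4R$. By Claim A, $B_{2R}(z)\cap\{\ell_x>2\eps R\}\subset O$. By \eqref{eq:cork}, every point of $\overline O\cap B_R(z)$ is within $12\eps R$ of some $x'\in O$ with $d_{x'}\ge3\eps R$. For this point, Claim A gives $\ell_x(x')>0$. Hence $\ell_x>-12\eps R$ on $\overline O\cap B_R(z)$. In particular, $-12\eps R<\ell_x(z)\le2\eps R$, and the flatness follows.
\end{proof}

Let $\kappa:=\sqrt{1-s^2}$ and
\[
F_0(X):=e^{sX}\cos(\kappa X).
\]
Then $QF_0=0$, and $F_0$ is positive for $|X|<\pi/(2\kappa)=L_s/(2s)$.

\begin{proof}[Proof of Theorem \ref{th:threshold}]
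Fix $L'\in(L,L_s)$ and a test function $F$ that equals $F_0$ near the interval $J:=[-L'/(2s),L'/(2s)]$. Let $\varphi$ be positive on $\overline{B_{1/2}}$. Rescale at $(z,R)$ with $R$ small. By Lemma \ref{lem:model}, each value of $X$ on $\{|x|\le1,\ 0<y\le1\}$ is within $o(1)$ of a value of $\frac1s\log\psi$ on $O\cap B_4$. For small $\delta$ we can therefore choose the factor $a$ so that $X\in J$ on this set. Then $E_\tau(QF)=0$, and Proposition \ref{prop:area} gives
\[
m_\tau\min_JF_0\le\max_JF_0+\eps(1+m_\tau).
\]
With $\eps:=\frac12\min_JF_0$, we get $m_\tau\le C(s,L)$ for all small $\tau$. This bound is uniform in $z$ and $R$, so (G3) and (G1) complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:KT}]
Under each of the three conditions, $\Omega$ is $\delta$-flat for every $\delta$, either by definition or by Lemma \ref{lem:flat}. So for every $\eps>0$, the results of Section \ref{sec:area} apply at all $(z,R)$ with $R$ small. We rescale there so that $X(0,1)=0$. We take $\varphi$ radially nonincreasing and constant on $B_{\varrho_0}$, for some $\varrho_0\in[1/2,1)$. Then $\varphi$ is a superposition of the functions $\1_{B_\varrho}$ with $\varrho\in[1/2,1]$.\smallskip

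Assume (i). For small $R$, we have $\int_{\partial\Omega}\varphi\dd\cH\le1+\eps$. Hence \eqref{eq:layers} gives $m_\tau\le1+C\eps$, and \eqref{eq:mass} gives $E_\tau(1)\le C\eps$, for $\tau\le\tau_0(\eps)$. Proposition \ref{prop:area} with $F=\tanh^2$ now yields
\begin{equation}\label{eq:vmo}
\int\tanh^2\big(\tfrac1s\log\psi\big)\dd\lambda_\tau+\int\tanh^2X(x,\tau)\dd\lambda_\tau(x)\le C\eps.
\end{equation}
For $\tau_0\le\tau\le1$ and small $R$, the same bound follows directly from Lemma \ref{lem:model}. By (G1), the mean of $\min\{1,|\log\psi|\}$ over $O_\tau\cap B_{1/2}$ is at most $C\sqrt\eps$ for all $\tau\le1/2$. This holds for both choices of $O$ and proves (ii) and (iii).\smallskip

Conversely, assume $\mo(O)=0$. Since $\sin(\kappa t)$ changes sign, there is a smooth function $h\ge1$, equal to one outside a compact set, with $\int_0^\infty h(t)e^{-st}\sin(\kappa t)\dd t=0$. Define
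\[
F(X):=\frac1\kappa\int_0^\infty h(X+t)e^{-st}\sin(\kappa t)\dd t.
\]
This function and its derivatives are bounded. It satisfies $F(0)=0$ and $QF=h\ge1$.

Apply the definition of $\mo(O)$ to the balls $B_\varrho$ with $\varrho\in[1/2,1]$. The case $\tau=\varrho$ and Lemma \ref{lem:model} show that the constants subtracted from $\log\psi$ tend to zero as $R\to0$. So for small $R$,
\[
\int\min\{1,|\log\psi|\}\dd\lambda_\tau\le\eps m_\tau\qquad\text{for all }\tau\le1/2.
\]
Since $|F(X)|\le C\min\{1,|X|\}$, Proposition \ref{prop:area} gives
\[
E_\tau(1)\le E_\tau(QF)\le C\eps(1+m_\tau)\qquad\text{for }\tau\le\tau_0.
\]
By \eqref{eq:mass}, $m_\tau\le1+C\eps(1+m_\tau)$. As $m_\tau$ is finite, $m_\tau\le1+C\eps$. Since $\varphi(0)\ge1/\omega_{d-1}$, property (G3) yields
\[
\cH(\partial\Omega\cap B_{\varrho_0})\le(1+C\eps)\,\omega_{d-1}.
\]
This holds uniformly in $z$ for all small $R$. Letting $\eps\to0$ and $\varrho_0\to1$ proves (i).
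\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:converse}]
For the first statement, combine Lemma \ref{lem:flat} with Theorem \ref{th:threshold} for $L=L_s/2$. In the second statement $\osc(O)=0$, so Theorem \ref{th:KT} applies.
\end{proof}

\begin{remark}\label{rem:trace}
Let $\Omega$ be vanishing chord-arc. The function $X(\cdot,\tau)$ varies by $o(1)$ on balls of radius $\tau$, and $\partial\Omega$ is Ahlfors regular. So \eqref{eq:vmo} shows, in the original variables, that
\[
\sup_{z\in\partial\Omega}\ \sup_{\tau\le R}\ \fint_{\partial\Omega\cap B_R(z)}\min\{1,|X(\cdot,\tau)-X(z,R)|\}\dd\cH\to0\qquad\text{as }R\to0.
\]
Hence $sX(\cdot,\tau)$ converges in measure on $\partial\Omega$ as $\tau\to0$. By Lemma \ref{lem:model}, the limit is the nontangential trace in measure of $\log\psi$, from both sides. It inherits the above estimate, so it belongs to $\mathrm{VMO}(\partial\Omega)$ by the John--Str\"omberg theorem \cite{StTo89}.
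\end{remark}

\section{Counterexamples}\label{sec:cex}

To prove Theorem \ref{th:counter}, we wrinkle a sphere at all scales and stop wherever $X$ is about to leave a prescribed interval. We first show that $X$ hardly changes along the scales at which no wrinkles are added.

\begin{lemma}\label{lem:frozen}
In the setting of Section \ref{sec:area}, rescale at $(z,R)$ with $R\le\delta R_0$. Suppose that for a fixed constant $C_0$, a unit vector $\nu$, and some $\tau\in(0,1]$ we have
\[
|x\cdot\nu|\le C_0\delta(\tau+|x|^2)\qquad\text{on }\partial\Omega\cap B_1.
\]
Then $X(0,\tau)-X(0,1)=o(1)$, uniformly in $\tau$.
\end{lemma}

\begin{proof}
Normalize $u$ as in Lemma \ref{lem:model}, and let $H^\pm:=\{x\cdot\nu>\mp C_0\delta(\tau+|x|^2)\}$. After possibly reversing $\nu$, we have $H^-\subset\Omega\subset H^+$ in $B_1$. Let $u^\pm$ be the bounded $s$-harmonic function in $H^\pm\cap B_1$ which is zero on $B_1\setminus H^\pm$ and equals $u$ outside $B_1$. By comparison, $u^-\le u\le u^+$.

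By Lemma \ref{lem:model}(1), (F1), and the uniqueness in (F2), we have $u^\pm-(x\cdot\nu)_+^s=o(1)$ locally uniformly in the open half-ball. By (F3), the quotients $u^\pm/\dist(\cdot,\partial H^\pm)^s$ are equicontinuous on $H^\pm\cap B_{1/2}$. So they equal $1+o(1)$ on these sets. At $x=\tau\nu/4$, the distances to $\partial H^\pm$ and to $\partial\Omega$ all equal $(1+o(1))\tau/4$. Hence $\psi(x)=1+o(1)$. Lemma \ref{lem:model} at scale $\tau$ gives $X(0,\tau)=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:counter}]
We may assume $L<2L_s$. Choose numbers
\[
\frac\pi{2\kappa}<\ell_1<\ell_2<\ell_3<\ell_4:=\frac L{2s}<\frac\pi\kappa.
\]
For every sufficiently small $\delta$, we construct a $C\delta$-flat example with pole $x_0=0$.\smallskip

\emph{Step 1: a family of flat sets.} Let $\mathbf w:\R^d\to\R^d$ have the components $\mathbf w_i(x):=\sum_{j=1}^d3^j\cos(2\pi ix_j)$ for $i=1,\dots,d$. For a unit vector $\nu$, we have $\mathbf w\cdot\nu=\sum_j3^jg_\nu(x_j)$ with a nonconstant periodic function $g_\nu$. On any line, the last nonconstant term oscillates more than all the others together. Being bounded and analytic, $\mathbf w\cdot\nu$ is therefore not affine on any segment. By compactness, there is $c_0>0$ such that on every $(d-1)$-dimensional unit disc, and for every $\nu$, its uniform distance from the affine functions is at least $c_0$.

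Fix a large $M=M(d)\ge4$ and let $r_k:=\delta^3M^{-k}$. For $\mathbf a=(a_{kj})\in[0,1]^{\mathbb N_0\times\mathbb Z^d}$, define
\[
h_k(x):=x+\delta r_k\,\mathbf w(x/r_k)\sum_ja_{kj}\,\theta(x/r_k-j),\qquad\Omega_0:=B_1,\qquad\Omega_{k+1}:=h_k(\Omega_k).
\]
The $h_k$ are diffeomorphisms, and $|\nabla^i(h_k-\mathrm{id})|\le C\delta r_k^{1-i}$ for $i\le2$. Let $\nu_k$ be the unit normal of $\partial\Omega_k$, and let $\Lambda_k$ be the best constant in $|(z'-z)\cdot\nu_k(z)|\le\Lambda_k|z'-z|^2$ for $z,z'\in\partial\Omega_k$. Taylor's formula gives $\Lambda_{k+1}\le2\Lambda_k+C\delta/r_k$. By induction, with $C$ independent of $M$,
\begin{equation}\label{eq:reach}
|(z'-z)\cdot\nu_k(z)|\le\frac{C\delta}{Mr_k}|z'-z|^2\qquad\text{for }z,z'\in\partial\Omega_k.
\end{equation}

Every trajectory $z_{k+1}=h_k(z_k)$ with $z_0\in\partial B_1$ converges to a point $z$, and $|z-z_k|\le C\delta r_k$. Let $\Sigma$ be the compact set of these limits. Let $\Omega$ consist of the points outside $\Sigma$ that lie in $\Omega_k$ for all large $k$. Then $\Omega$ is open and agrees with $\Omega_k$ outside the $C\delta r_k$-neighborhood of $\partial\Omega_k$. We use \eqref{eq:reach} at the scales $r_k\le R\le Mr_k$, and the unit sphere at the scales $r_0\le R\le\delta$. This shows that $\partial\Omega=\Sigma$ and that $\Omega$ is $(C\delta,\delta)$-flat. So Section \ref{sec:area} applies at all scales $r_k$.

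Call a pair $(z,k)\in\partial\Omega\times\mathbb N_0$ \emph{active} if $a_{kj}=1$ whenever $|r_kj-z|\le(3+\sqrt d)r_k$. For an active pair,
\begin{equation}\label{eq:nonflat}
\partial\Omega\cap B_{2r_k}(z)\text{ is not within distance }c_0\delta r_k/2\text{ of any hyperplane}.
\end{equation}
Indeed, let $x$ range over the disc of radius $r_k$ tangent to $\partial\Omega_k$ at $z_k$. By \eqref{eq:reach}, each point $x+\delta r_k\mathbf w(x/r_k)$ is within $C\delta r_k/M$ of $\partial\Omega\cap B_{2r_k}(z)$. If $C/M<c_0/2$, then \eqref{eq:nonflat} follows from the choice of $c_0$.\smallskip

\emph{Step 2: the choice of $\mathbf a$.} We multiply all Green functions by the constant for which $\psi\to1$ at the boundary in the case of the unit ball. Let $\vartheta:\R\to[0,1]$ be Lipschitz, equal to one on $[-\ell_2,\ell_2]$, and zero outside $(-\ell_3,\ell_3)$. Where $|c|\ge1$, we set $\vartheta(X):=0$. Then $\vartheta(X(Z))$ is a continuous function of $U(Z)$ and $\partial_yU(Z)$. We claim that $\mathbf a$ can be chosen so that
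\begin{equation}\label{eq:fixed}
a_{kj}=\min_{0\le i\le k}\iota\Big(\frac{r_i}{r_k}\,\vartheta\big(X(r_kj,r_i)\big)^2\Big),\qquad\text{where }\iota(q):=\min\{1,(2q-1)_+\}.
\end{equation}
Here $X$ belongs to the limit set $\Omega$ determined by $\mathbf a$.

If the parameters converge coordinatewise, then the boundaries converge in Hausdorff distance. The Green functions then converge in $L^1$, by (F5), the Arzel\`a--Ascoli theorem, and the maximum principle. So the right-hand side of \eqref{eq:fixed} defines a continuous self-map of the compact convex set $[0,1]^{\mathbb N_0\times\mathbb Z^d}$. The Schauder--Tychonoff theorem gives a fixed point, which we use from now on.\smallskip

\emph{Step 3: the oscillation.} We start with a consequence of \eqref{eq:fixed}.\smallskip

\textbf{Claim B.} Let $z\in\partial\Omega$ and $i\le k$. If $r_i\vartheta(X(x,r_i))^2\le r_k$ for some $x$ with $|x-z|\le(3+\sqrt d)r_k$, then $X(z,r_k)=X(z,r_i)+o(1)$.\smallskip

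Since $r|\nabla X|=o(1)$, the hypothesis implies
\[
r_i\vartheta(X(x',r_i))^2\le Cr_k+o(1)\frac{|x'-z|^2}{r_i}\qquad\text{for }x'\in B_{Cr_i}(z).
\]
Let $z'\in\partial\Omega\cap B_{r_i}(z)$ have the trajectory $(z'_m)$. If $z'\ne z'_i$, let $m\ge i$ be the first index with $z'_{m+1}\ne z'_m$. Then $|z'-z'_i|\le C\delta r_m$, and some $x'=r_mj$ within $Cr_m$ of $z'$ has $a_{mj}>0$. By \eqref{eq:fixed},
\[
r_m\le2r_i\vartheta(X(x',r_i))^2\le Cr_k+o(1)\frac{|z'-z|^2+r_m^2}{r_i}.
\]
The term with $r_m^2$ can be absorbed. So in all cases, $|z'-z'_i|\le C\delta(r_k+|z'-z|^2/r_i)$. In particular, $|z-z_i|\le C\delta r_k$. Now \eqref{eq:reach} gives
\[
|(z'-z)\cdot\nu_i(z_i)|\le C\delta\Big(r_k+\frac{|z'-z|^2}{r_i}\Big),
\]
and Lemma \ref{lem:frozen} proves Claim B.\smallskip

Comparison with the Green functions of the balls $B_{1\pm C\delta r_0}$ shows that $X(z,r_0)=o(1)$ for $z\in\partial\Omega$. Also, $X(z,r_{k+1})=X(z,r_k)+o(1)$. If $i$ is the first index with $|X(z,r_i)|\ge\ell_3$, then Claim B applies with $x=z$ and every $k\ge i$. Hence $|X(z,r_k)|\le\ell_3+o(1)$ for all $z$ and $k$. For small $\delta$, Lemma \ref{lem:model} yields
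\begin{equation}\label{eq:range}
|X|<\ell_4\ \text{ on }\{0<d_Z\le2r_0\},\qquad|\log\psi|\le L/2\ \text{ on }\{0<d_x\le r_0\}.
\end{equation}
Thus $\osc(\Omega)\le L$ and $\osc(\Omega^-)\le L$.

Next, every pair with $|X(z,r_k)|\le\ell_1$ is active. Otherwise, \eqref{eq:fixed} gives $i\le k$ and $x$ as in Claim B, with $\vartheta(X(x,r_i))<1$. Then $|X(x,r_i)|>\ell_2$, and so $|X(z,r_k)|\ge\ell_2-o(1)>\ell_1$.\smallskip

\emph{Step 4: active pairs create area.} We claim that there is $c_1>0$, which may depend on $\delta$, such that
\begin{equation}\label{eq:energy}
\int_{\{|Z-(z,r_k)|<r_k/4\}}|A|^2\dd\mu\ge c_1r_k^{d-1}\qquad\text{for all active }(z,k).
\end{equation}
Otherwise, we rescale along a sequence of active pairs, with $U(0,1)=1$. By Harnack's inequality, a subsequence of the extensions converges smoothly in $\{y>0\}$. The limit is real analytic and has $A=0$ near $(0,1)$.

There, $X$ is constant by \eqref{eq:A}. Hence $\ell:=y\sinh t$ satisfies $\partial_y\ell=0$ and $\partial_{ij}\ell=A_{ij}/r=0$ for $i,j\le d$. So $\ell$ is an affine function of $x$. The limit is thus a multiple of $(\ell+\sqrt{\ell^2+y^2})^s$, first locally and then everywhere, and it has $r^2=\ell^2+y^2$. Along the sequence, $r$ is uniformly comparable to $d_Z$ on $\{|Z|\le4\}$. Letting $y\to0$, we see that the limit of the distance functions is comparable to $|\ell|$ on $B_3$. By flatness, $\ell$ is not constant. So the rescaled boundaries approach the hyperplane $\{\ell=0\}$ in $B_2$. This contradicts \eqref{eq:nonflat}.\smallskip

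\emph{Step 5: the dimension.} Choose $b\in(0,1)$ with $F_0\le-4b$ on $\{\ell_1\le|X|\le\ell_4\}$. Call $(z,k)$ \emph{good} if $F_0(X(z,r_k))\ge-2b$. All pairs $(z,0)$ are good. We apply Proposition \ref{prop:area} with $O=\Omega$, with $\varphi$ supported in $B_{1/2}$, and with $\eps:=b/20$. As test functions we take $1$ and a function that equals $F_0$ on $[-\ell_4,\ell_4]$. These choices do not depend on $\delta$.

Rescale at a good pair, with $a=1$. By \eqref{eq:range}, we get for $\tau\le\tau_0$
\[
m_\tau\ge\frac9{10}+\frac12E_\tau(1),\qquad\int F_0(X(x,\tau))\dd\lambda_\tau\ge-2b-\frac b{20}(1+m_\tau).
\]
Put $\mathcal G_\tau(q):=\{x\in O_\tau\cap B_{1/2}\mid F_0(X(x,\tau))\ge-qb\}$. Integrating $F_0+3b$ and $F_0+b$, we obtain
\begin{equation}\label{eq:good}
\lambda_\tau(\mathcal G_\tau(3))\ge c_2,\qquad\lambda_\tau(\mathcal G_\tau(1))\ge c_2(m_\tau-3)
\end{equation}
for some $c_2=c_2(s,L)>0$.

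Let $\tau=M^{-m}$. A boundary point $z'$ nearest to a point of $\mathcal G_\tau(3)$ satisfies $F_0(X(z',\tau))>-4b$. So $|X(z',\tau)|\le\ell_1$, and $z'$ is active at scale $\tau$. Take a maximal $\tau$-separated family $\{z_j\}$ of such points. By \eqref{eq:good} and (G2),
\[
c_2\le C\sum_j\tau^{d-1}\inf_{B_{2\tau}(z_j)}\varphi+C\tau^{1/2}.
\]
By \eqref{eq:energy}, the layer $\{3\tau/4<d_Z<5\tau/4\}$ therefore contributes a fixed positive amount to $\int|A|^2\varphi\dd\mu$ once $m$ is large. These layers are disjoint. Hence $E_\tau(1)\to\infty$ and $m_\tau\to\infty$ as $m\to\infty$, uniformly over all good pairs.

A boundary point nearest to a point of $\mathcal G_\tau(1)$ is good at scale $\tau$. By \eqref{eq:good}, a maximal $4\tau$-separated family of such points has at least $C^{-1}(m_\tau-3)\tau^{1-d}$ elements. We fix $m$ so large that this number is at least $2\tau^{1-d}$ for all good pairs.

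Thus the ball $B_{r_k}(z)$ of any good pair contains the closed balls of at least $2M^{m(d-1)}$ good pairs $(z',k+m)$, with $4r_{k+m}$-separated centers. Iteration produces a Cantor set in $\partial\Omega$. By the mass distribution principle, its Hausdorff dimension is at least
\[
d-1+\frac{\log2}{m\log M}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:modulus}]
Since $\osc(\Omega)<\infty$, we have $u\asymp d_x^s$ near $\partial\Omega$. For $z\in\partial\Omega$, let $v_t$ be the solution with datum $\1_{\Omega^c\setminus B_t(z)}$. It satisfies $v_t\le C\min\{1,t^{-2s}\}$ in $\Omega$. We apply (F4) to $v_t$ and $u$ in $B_R(z)$, where $R:=\min\{t,R_1\}$ for a small fixed $R_1$, with a point $x'$ such that $d_{x'}\ge R/8$. This gives
\[
v_t(x)\le C\Big(\frac{|x-z|}t\Big)^s\qquad\text{for all }x\in\Omega,\ t>0.
\]
As in \cite[Proposition 3.2]{Gru25}, we decompose the datum according to the distance from $z$. For $x\in\Omega$ with $|x-z|\le h$, we obtain
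\[
|w(x)-g(z)|\le C\sum_{k\ge0}2^{-ks}\omega(2^kh)\le Ch^s\int_h^\infty\frac{\omega(t)}{t^{1+s}}\dd t=:\sigma(h).
\]
Let $|\mathbf h|=h$. Since $\omega(h)\le C\sigma(h)$, it follows that $|w(\cdot+\mathbf h)-w|\le C\sigma(h)$ outside $\Omega\cap(\Omega-\mathbf h)$. Inside this set, the difference is $s$-harmonic, and the maximum principle gives the same bound.
\end{proof}

\end{document}
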